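\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Einstein Four-Manifolds of Arbitrarily Small Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that there are closed Einstein $4$-manifolds with $\Ric=3g$ and
arbitrarily small diameter, and hence arbitrarily large first eigenvalue. They may be
taken either to be simply connected or to have Euler characteristic $16$. This
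disproves a conjecture of Collins, Jafferis, Vafa, Xu and Yau in dimension four, the
lowest dimension in which it can fail.
\end{abstract}

\maketitle

\section{Introduction.}

Let $(M,g)$ be a closed $n$-manifold satisfying the Einstein equations
\begin{equation}\label{e1.1}
\Ric_g=(n-1)g .
\end{equation}
By Myers' theorem, $\diam M\le\pi$. This paper is concerned with bounds in the opposite
direction. Collins, Jafferis, Vafa, Xu and Yau \cite[Conjecture 1]{CJ} conjectured that
\eqref{e1.1} implies
\begin{equation}\label{e1.2}
\diam M\ge c(n)>0\quad\text{and}\quad\lambda_1(M)\le C(n),
\end{equation}
where $\lambda_1$ is the first non-zero eigenvalue of the Laplacian. In physical terms,
\eqref{e1.2} says that the size of a positive Einstein manifold cannot be separated from
the length scale set by its Ricci curvature.

The conjecture holds for spherical space forms, and so for $n\le3$, and for
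K\"ahler--Einstein metrics, cf.~\cite{CJ}. In dimension seven, candidate counterexamples
were proposed in \cite{Cr,V}, and a counterexample has been announced, cf.~\cite{X1} and
the forthcoming work cited there. In dimension four, infinitely many new positive
Einstein manifolds were recently found in \cite{O,LS,CS}. The closest result in this
dimension is due to Firester \cite{F}, who constructs metrics with $2<\Ric<4$ and
$\diam\to0$ on connected sums of more and more copies of $S^2\times S^2$. Those metrics
are not Einstein, and \eqref{e1.2} for $n=4$ is left open there.

We prove the following.

\begin{theorem}\label{t1.1}
For every sufficiently large integer $N$, there is a closed oriented Einstein
$4$-manifold $(M_N,g_N)$ with $\Ric_{g_N}=3g_N$, $\chi(M_N)=16$ and $\pi_1(M_N)=\Z/N$,
such that $M_N$ and its universal cover both satisfy
\[
\diam\le\frac{C}{\log N},\qquad\lambda_1\ge c\,(\log N)^2 ,
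\]
with $c,C>0$ independent of $N$. After rescaling, $(M_N,g_N)$ converges in the
Gromov--Hausdorff topology to the surface of a cube.
\end{theorem}

Taking products of the universal covers gives:

\begin{corollary}\label{c1.2}
Both bounds in \eqref{e1.2} fail for simply connected manifolds in dimension four, and in
every dimension divisible by four.
\end{corollary}

The metrics are obtained by gluing. The main part of $M_N$ is a very thin $2$-torus
bundle over the surface of a cube, with the vertices removed. It carries a metric with
Einstein constant about $\pi\alpha^2$, where $\alpha$ is of order $1/\log N$. At each
vertex this metric is asymptotic to a Ricci-flat Kasner metric, along which the cone
angle slowly opens from $3\pi/2$ to $2\pi$. There it is closed off by the periodic
Schwarzschild metric of Myers \cite{My} and Korotkin--Nicolai \cite{KN}.

The idea that a dilute periodic Schwarzschild metric can close a cone angle, and at the
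same time act as a source of positive Ricci curvature, is due to Firester \cite{F},
following Ozuch \cite{O}. A black hole metric is also glued into a torus-collapsed
Einstein metric in \cite{X2}. The base in \cite{F} is a $3$-orbifold, and each singular
circle carries many black holes. Here the base is a surface, and each vertex carries just
one. The equations on the base can then be solved up to an exponentially small error.
The remaining obstructions lie in a six-dimensional space of Cauchy data, where they are
removed by an explicit transversality calculation.

The two building blocks are constructed in \S 2 and \S 3 and are joined in \S 4. The
linearized operator is studied in \S 5, and Theorem \ref{t1.1} is proved in \S 6.

\medskip

We use the following notation, cf.~\cite{B}. The Bianchi operator is
$\beta=\delta+\frac12d\tr$, and $\delta^*X=\frac12{\mathcal L}_Xg$. Set
$P=\nabla^*\nabla-2\mathring R$ and, for a constant $\Lambda$, $E(g)=\Ric_g-\Lambda g$. Then
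\begin{equation}\label{e1.3}
2E'(h)=Ph-2\delta^*\beta h+E\circ h+h\circ E,\qquad
2\beta\delta^*=\nabla^*\nabla-\Ric,\qquad\beta_gE(g)=0 .
\end{equation}
On functions, $\Delta=\dv\nabla$. Each region below comes with a length scale $\varrho$.
For the metrics of \S\S 2--4 and their errors, $T=O(w)$ means
$\varrho^j|\nabla^jT|\le Cw$ for $j\le6$. The symbol $O_1(\alpha)$ denotes a function of
$\alpha$ which is $O(\alpha)$ and has bounded derivative. Constants never depend on
$\alpha$ or $N$.

\section{Kasner Metrics and the Caps.}

Let $\Gamma=\Z^2+\Z\cdot\frac1N(1,1)$ and $T^2=\R^2/\Gamma$, with coordinates
$(\theta_1,\theta_2)$, and let $\theta_0\in\R/2\pi\Z$. For small $\alpha>0$ put
\begin{equation}\label{e2.1}
p=(p_0,p_1,p_2)=\frac{(1-\alpha,\ \alpha,\ \alpha^2-\alpha)}{1-\alpha+\alpha^2},
\qquad\one=(1,1,1),\qquad p'=\frac{dp}{d\alpha}.
\end{equation}
Then $\one\cdot p=p\cdot p=1$, so that for each $q\in\R^3$ the Kasner metric
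\begin{equation}\label{e2.2}
g_K(\alpha,q)=dt^2+\sum_{i=0}^2e_i^2,\qquad e_i=e^{q_i}t^{p_i}d\theta_i,
\end{equation}
is Ricci-flat. Multiplying it by $\eps^2$ and rescaling $t$ replaces $q$ by
$q+(\one-p)\log\eps$. The level sets of $t$ have volume $At$, for a constant $A$. The
vector $p'$ is orthogonal to $\one$ and $p$, and these three vectors remain a basis of
$\R^3$ at $\alpha=0$.

\begin{lemma}\label{l2.1}
On $g_K$, let $h=2u_t\,dt^2+2\sum u_ie_i^2+2y\,e_1e_2$, with coefficients depending only on
$s=\log t$. Put $u=(u_t,u_0,u_1,u_2)$ and $\mu=\mu(u)=u_t-\sum p_iu_i$. Then $t^2Ph$ has
the same form, with coefficients
\begin{equation}\label{e2.3}
-\partial_s^2u+2\mu\,(1,-p)\quad\text{and}\quad-\partial_s^2y+(p_1-p_2)^2y ,
\end{equation}
and $t\beta h=\big(\sum\partial_su_i-\partial_su_t-2\mu\big)dt$.
\end{lemma}

\begin{proof}
The sectional curvatures are $K_{ti}=p_i(1-p_i)/t^2$ and $K_{ij}=-p_ip_j/t^2$. For
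diagonal $h$, the quantity $\frac{t^2}4\big(|\nabla h|^2-2\langle\mathring Rh,h\rangle\big)$
is therefore
\[
|\partial_su|^2+2\sum p_i(u_t-u_i)^2-2\sum_{i<j}p_ip_j(u_i-u_j)^2=|\partial_su|^2+2\mu^2 .
\]
The volume element is $At\,dt$, which gives the first formula. The tensors
\[
k_i=e^{2q_i}t^{2p_i}d\theta_1d\theta_2,\qquad i=1,2,
\]
are transverse-traceless and arise from linear changes of $(\theta_1,\theta_2)$, so
$Pk_i=0$. They have $y=ct^{\pm(p_1-p_2)}$, which gives the second formula. The last
follows from $(\delta h)(\partial_t)=-\frac2t(\partial_su_t+\mu)$.
\end{proof}

Next we recall Green's formula for the Einstein equations. For a hypersurface $\Sigma$
with induced metric $\gamma$, second fundamental form $S$ and mean curvature $H$, let
$\Pi=(S-H\gamma)\,dv_\gamma$, with indices raised. Set
\[
\Omega_\Sigma(h,k)=\int_\Sigma\langle\Pi'(h),k\rangle-\langle\Pi'(k),h\rangle .
\]
On a compact domain $D$, the action $\int_D(\mathrm{scal}-2\Lambda)+2\int_{\partial D}H$ has first
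variation $-\int_D\langle E-\frac12(\tr E)g,h\rangle-\int_{\partial D}\langle\Pi,h\rangle$,
cf.~\cite{GH}. Its second variation is symmetric, and so at any metric
\begin{equation}\label{e2.4}
|\Omega_{\partial D}(h,k)|\le C\int_D|E'(h)||k|+|h||E'(k)|+|E||h||k| .
\end{equation}

Let ${\mathcal V}$ be the six-dimensional space of tensors
$\dot\alpha\,\partial_\alpha g_K+\dot q\cdot\partial_qg_K+c_1k_1+c_2k_2$, with coordinates
$(\dot\alpha,\dot q,c_1,c_2)$.

\begin{lemma}\label{l2.2}
Let $\Sigma$ be a level set of $t$, with normal $\partial_t$. On ${\mathcal V}$,
\begin{equation}\label{e2.5}
A^{-1}\Omega_\Sigma=2(\one\cdot\dot q)\wedge(p\cdot\dot q)+2\dot\alpha\wedge(p'\cdot\dot q)
+\tfrac12(p_1-p_2)\,c_1\wedge c_2 .
\end{equation}
This form is non-degenerate, with inverse $O(\alpha^{-1})$. Also
$\Omega_\Sigma({\mathcal L}_Xg_K,k)=0$ for all $k\in{\mathcal V}$ and all vector fields $X$.
\end{lemma}

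\begin{proof}
On the family \eqref{e2.2}, the $1$-form $\int_\Sigma\langle\Pi,d\gamma\rangle$ equals
$2A(p-\one)\cdot dq$, and $d\log A=\one\cdot dq$. Its exterior derivative gives the first
two terms. The $k_i$ are $\Omega$-orthogonal to diagonal tensors by parity in $\theta_1$.
On the $k_i$, $\Omega_\Sigma$ is
$\frac12\int\langle\nabla_th,k\rangle-\langle\nabla_tk,h\rangle$, which gives the third term.
For the last statement, cut $X$ off on one side of $\Sigma$ and apply \eqref{e2.4} with
$\Lambda=0$.
\end{proof}

The caps are the metrics of \cite{My,KN}. Their behavior at the horizon is that of a
distorted black hole \cite{GeH}, and the computation below follows \cite[\S 4]{F}. We
include it because the dependence on $\alpha$ is needed.

\begin{proposition}\label{p2.3}
For small $\alpha>0$ there is a complete Ricci-flat manifold $(Y,g^{in}_\alpha)$ with the
following properties.

{\rm (i)} Its end is $\{t\ge2\}\times S^1\times T^2$. There, with $\varrho=t$,
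\[
g^{in}_\alpha-g_K(\alpha,q^{in})=O(t^{-1}),\qquad
q^{in}=(0,\ \log4\pi\alpha,\ \log N)+O_1(\alpha).
\]

{\rm (ii)} $Y$ contains the region $\{\alpha\le R\le\frac13\}$ of the Riemannian
Schwarzschild manifold of mass $\alpha/2$, with area radius $R$. There, with $\varrho=R$,
the two metrics differ by $O(\alpha)$.

{\rm (iii)} Over compact subsets of $(\R^2\times\R/\Z)\setminus\{0\}$, with $\varrho=1$, the
metric differs by $O(\alpha)$ from a flat circle bundle with fibers of length
$4\pi\alpha$. The regions {\rm (i)--(iii)} cover $Y$.

{\rm (iv)} After a suitable identification of the manifolds for nearby $\alpha$, one has
$\partial_\alpha g^{in}_\alpha=O(\alpha^{-1})$ off the end, and
$\partial_\alpha(g^{in}_\alpha-g_K)=O(\alpha^{-1}t^{-1})$ on the end.

{\rm (v)} Rotations and reflections of $\theta_0$, translations of $\theta_1$, and the map
$(\theta_1,\theta_2)\mapsto-(\theta_1,\theta_2)$ extend to isometries. The form $d\theta_2$
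extends to a closed invariant $1$-form on $Y$.
\end{proposition}

\begin{proof}
Use cylindrical coordinates $(\rho,\theta_0,z)$ on $\R^3$. The Weyl metric
\[
e^{2U}d\tau^2+e^{-2U}\big(e^{2k}(d\rho^2+dz^2)+\rho^2d\theta_0^2\big)
\]
is Ricci-flat if $U(\rho,z)$ is harmonic, $k_\rho=\rho(U_\rho^2-U_z^2)$ and
$k_z=2\rho U_\rho U_z$. Let $G$ be the Green's function of $\R^2\times\R/\Z$ with
$\Delta G=2\pi\delta_0$ and $G-\log\rho\to0$ at infinity, and take
\[
U=\int_{-\alpha/2}^{\alpha/2}G(\rho,z-z')\,dz',\qquad k(0,\tfrac12)=0 .
\]
Thus $U$ is singular along a periodic row of rods of length $\alpha$ on the axis. Both $U$
and $k$ are even about $z=0$ and about $z=\frac12$, and hence periodic. So $k=0$ on the
axis between the rods, and the metric is smooth there. Away from the origin, $U/\alpha$ and
$k/\alpha^2$ are smooth up to $\alpha=0$. For $\rho\ge1$ they equal $\log\rho$ and
$\log\rho+c(\alpha)$, up to errors $O(e^{-\rho})$ with all derivatives.

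Near the origin, put $\rho^2=R(R-\alpha)(1-v^2)$ and $z=(R-\frac\alpha2)v$, and let
$f=1-\alpha/R$. Write $U=U_0+\bar U$ and $k=k_0+\bar k$, where $U_0=\frac12\log f$ and
$k_0$ are the Schwarzschild potentials. Then $\bar U/\alpha$ is a smooth function of
$(\rho^2,z,\alpha)$, and the equations for $k$ give
\[
\partial_v\bar k=\alpha\bar U_z+\rho\bar U_\rho\,\partial_v\bar U+R(R-\alpha)\bar U_z\,\partial_R\bar U,
\qquad\bar k|_{v=\pm1}=0 .
\]
Hence $\bar k/\alpha^2$ is smooth in $(R,v,\alpha)$. Moreover $\bar k=2\bar U-2\bar u$ at
$R=\alpha$, where $\bar u=\bar U(0,\pm\frac\alpha2)$. Set
$\tau=4\pi\alpha e^{-2\bar u}\theta_1$, with $\theta_1\in\R/\Z$. The metric becomes
\[
e^{2\bar U-4\bar u}f\,(4\pi\alpha\,d\theta_1)^2
+e^{2\bar k-2\bar U}\Big(\frac{dR^2}f+\frac{R^2dv^2}{1-v^2}\Big)
+e^{-2\bar U}R^2(1-v^2)d\theta_0^2 .
\]
The first two exponentials agree at $R=\alpha$, and the last two agree at $v=\pm1$. So this
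equals
\[
(1+\alpha F_1)\big(f\,(4\pi\alpha\,d\theta_1)^2+f^{-1}dR^2\big)+(1+\alpha F_2)R^2g_{S^2}
+\alpha F_3\,dR^2+\alpha F_4R^2dv^2 ,
\]
where the $F_j(R,v,\alpha)$ have bounded derivatives. This proves smoothness at $R=\alpha$,
and (ii).

Put $z=N\theta_2$, and let $Y$ be the quotient by
$(\theta_1,z)\mapsto(\theta_1+\frac1N,z+1)$. Then (iii) and (v) are clear. Statement (i)
follows on setting $t=e^{\alpha^2c(\alpha)}\rho^d/d$, with $d=1-\alpha+\alpha^2$. For (iv),
identify the manifolds by means of $(R/\alpha,v)$ near the origin, $(t,z)$ on the end, and
$(\rho,z)$ in between, interpolating by fixed cutoffs, and differentiate the formulas above.
\end{proof}

\section{Einstein Metrics over the Cube.}

Let $(B,g_0)$ be the surface of the unit cube. It is flat, has area $6$, and has eight cone
points of angle $3\pi/2$. Let $r$ be the distance to the nearest vertex, and near a vertex
let $\theta_0$ be $\frac43$ times the polar angle. Give the vertices signs, with adjacent
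vertices opposite.

The full symmetry group of the cube acts on $B\times T^2$: an element which reverses the
signs also interchanges $\theta_1$ and $\theta_2$. Together with the map $-1$ on $T^2$, this
generates a finite group $\G$, which is transitive on the vertices. All local formulas
below are written at a positive vertex.

\begin{proposition}\label{p3.1}
For small $\alpha>0$ and any $\ell>0$, there is a constant
$\Lambda(\alpha)=\pi\alpha^2(1+O_1(\alpha))$ and a $\G$-invariant, $T^2$-invariant metric
$g^{out}_{\alpha,\ell}$ on the product of $T^2$ with the complement of eight small discs in
$B$, with the following properties.

{\rm (i)} Over compact sets disjoint from the vertices,
$g^{out}_{\alpha,\ell}=g_0+\ell^2(d\theta_1^2+d\theta_2^2)+O(\alpha)$, with $\varrho=1$.

{\rm (ii)} Near a vertex there is a coordinate $t=t(r)$, with
$e^{-1/(2\alpha^2)}\le t\le\frac15$, in which, with $\varrho=t$,
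\[
g^{out}_{\alpha,\ell}-g_K(\alpha,q^{out})=O(t^{1/3}),\qquad
q^{out}=(\log\tfrac34,\ \log\ell,\ \log\ell)+O_1(\alpha).
\]

{\rm (iii)} $\varrho^2(\Ric-\Lambda g^{out}_{\alpha,\ell})=O(e^{-1/(3\alpha^2)})$.

{\rm (iv)} For a fixed $C$, $\partial_\alpha g^{out}_{\alpha,\ell}=O(\alpha^{-C})$, and the
$\alpha$-derivatives of the errors in {\rm (ii), (iii)} satisfy the same bounds multiplied
by $\alpha^{-C}$. Near the vertices, derivatives are taken at fixed $t$.
\end{proposition}

\begin{proof}
For constants $b>0$, $\gamma$, $\lambda$, put $a=(b(1+\gamma)+b^2/4)^{1/2}$ and
$\Lambda=b\lambda$. Consider
\[
g=e^{2\nu}g_0+\ell^2\big(e^{2\phi_1}d\theta_1^2+e^{2\phi_2}d\theta_2^2\big),\qquad
\phi_{1,2}=\tfrac b2\Phi\pm a\Psi .
\]
By the warped product formulas, the fiber components of $E=\Ric-\Lambda g$ and the trace of
its base component vanish exactly when, with respect to $g_0$,
\begin{equation}\label{e3.1}
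\begin{gathered}
\Delta\Phi+b|d\Phi|^2+2\lambda e^{2\nu}=0,\qquad
\Delta\Psi+b\langle d\Phi,d\Psi\rangle=0,\\
\Delta\nu+a^2|d\Psi|^2-\tfrac14b^2|d\Phi|^2=0 .
\end{gathered}
\end{equation}
In that case $-E$ is the trace-free part of $\sum(\nabla^2\phi_i+d\phi_i^2)$, computed in
$e^{2\nu}g_0$.

\smallskip
{\em Solution of \eqref{e3.1}.} Fix a smooth function $\zeta:(-\infty,0]\to[1,3]$ which
equals $1/(1+x)$ on $[-\frac12,0]$ and is constant for $x\le-1$. Fix a cutoff $\chi(r)$
equal to $1$ for $r\le\frac14$ and to $0$ for $r\ge\frac13$. For $b\ge0$ let
\[
F_b=\chi(r)\int_0^{\log r}\zeta(bx)\,dx,\qquad J_b=\Delta F_b+b|dF_b|^2 .
\]
On $r_*\le r\le\frac14$, where $r_*=e^{-1/(2b)}$, one has $e^{bF_b}=1+b\log r$ and so
$J_b=0$. Let $T_b$ be the part of $J_b$ supported in $r\le r_*$, with $T_0=0$. Writing
$\pm$ for the sign of the nearest vertex, set
\[
\Phi=F_b+f_1,\qquad\Psi=\pm F_b+f_2,\qquad\nu=(1+\gamma)F_b-F_0+f_3 .
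\]
When all $f_j=0$ and $\lambda=0$, the left sides of \eqref{e3.1} are $J_b$, $\pm J_b$ and
$(1+\gamma)J_b-J_0$. We solve \eqref{e3.1} with its right sides replaced by $T_b$,
$\pm T_b$ and $(1+\gamma)T_b$. This leaves the equations unchanged for $r\ge r_*$.

Let ${\mathcal X}$ be the space of functions which near each vertex are a constant plus an
element of $rC^{10,1/2}$, and let ${\mathcal Y}=r^{-1}C^{8,1/2}$. The H\"older norms are taken
in the coordinates $(\log r,\theta_0)$. The weight $1$ lies between the consecutive indicial
roots $0$ and $\frac43$. Thus $\Delta:{\mathcal X}\to{\mathcal Y}$ has the constants as kernel
and the functions of integral zero as image. We take $f_1,f_3\in{\mathcal X}$ invariant under
the cube group and zero at the vertices, and $f_2\in{\mathcal X}$ transforming like the signs
of the vertices.

At $b=0$ the equations are
\[
\Delta f_1+J_0+2\lambda e^{2(\gamma F_0+f_3)}=0,\qquad\Delta f_2\pm J_0=0,\qquad
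\Delta f_3+\gamma J_0=0 .
\]
Since $\int_BJ_0=-8\cdot\frac{3\pi}2=-12\pi$, they have a solution with $\gamma=0$, $f_3=0$
and $\lambda=\pi$. The linearization in $(f_1,f_2,f_3,\gamma,\lambda)$ at this solution is
an isomorphism: solve first for $(f_3,\gamma)$, then for $f_2$, and then for $(f_1,\lambda)$.

For $b>0$, apart from $e^{2\nu}$ and the smooth, compactly supported $J_b-T_b$, the new
terms are products $\langle dF_b,df_j\rangle$ and $\langle df_i,df_j\rangle$ with
coefficients $O(b)$. These are $O(b)$ in ${\mathcal Y}$. Their $b$-derivatives are bounded,
because $x\zeta'(x)$ is bounded. For $|\gamma|\le\frac14$ one has $e^{2\nu}\le Cr^{-1/2}$,
and differentiating $e^{2\nu}$ in $b$ or $\gamma$ costs only powers of $\log r$. The
contraction principle thus gives a solution for small $b$. It lies within $O(b)$ of the
solution at $b=0$, and for $b>0$ it is $C^1$ in $b$, with bounded derivative.

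\smallskip
{\em The ends.} Let $c$ be the value of $f_2$ at a positive vertex, and let
$D=1+\gamma+b$. On $r_*\le r\le\frac14$ put $t=e^{DF_b}/D$. If the $f_j$ are replaced by
their values at the vertex, then $dt=e^\nu dr$, and $g$ is exactly of the form
\eqref{e2.2}, with
\[
p=D^{-1}(1+\gamma,\ \tfrac b2+a,\ \tfrac b2-a),\qquad
q=(\log\tfrac34,\ \log\ell+ac,\ \log\ell-ac)+p\log D .
\]
The choice of $a$ gives $\one\cdot p=p\cdot p=1$. So $p$ has the form \eqref{e2.1}, where
$\alpha^2/(1-\alpha+\alpha^2)=b/D$. Use $\alpha$ as the parameter, so that
$b=\alpha^2(1+O_1(\alpha))$. The actual metric differs from this Kasner metric by $O(r)$,
and $r\le Ct^{1/3}$ because $|F_b|\le2|\log r|$. Finally, $t\ge e^{-1/(2\alpha^2)}$ gives
$1+b\log r\ge e^{-1/2}-o(1)$, and so $r\ge4r_*$. This proves (i) and (ii).

\smallskip
{\em The trace-free equation.} For $r>r_*$, the Bianchi identity says that the trace-free
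tensor $e^{b\Phi}E$ is divergence-free on $B$. It is therefore the real part of a
holomorphic quadratic differential $Q$. Since the Kasner metric is Ricci-flat,
$|Q|_{g_0}\le Cr^{-1}$. Since $Q$ is invariant under quarter turns, it vanishes to second
order at the six face centers.

On the Riemann sphere $B$ there is a quadratic differential $Q_0$ whose divisor consists of
double poles at the eight vertices and double zeros at the six face centers. Near the
vertices, $|Q_0|_{g_0}$ is comparable to $r^{-2}$. The function $Q/Q_0$ is holomorphic on
$r\ge2r_*$ and is $O(r_*)$ on the boundary, hence everywhere. With the Cauchy estimates, this
gives $\varrho^2E=O(r_*)$, and so (iii). The same argument applies to $\partial_bQ$. The
other bounds in (iv) follow by differentiating the formulas above, using
$|\log r|\le1/b$.
\end{proof}

\section{The Approximate Solution.}

Scale the cap by $\eps=e^{-L}$. The Kasner metrics of $\eps^2g^{in}_\alpha$ and
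$g^{out}_{\alpha,\ell}$ coincide when $q^{in}-L(\one-p)=q^{out}$. One of these three
equations determines $\ell$. The other two are
\begin{equation}\label{e4.1}
(1-p_0)L=\log\tfrac43+O_1(\alpha),\qquad
\log N=(p_1-p_2)L+\log4\pi\alpha+O_1(\alpha),
\end{equation}
where the error terms depend only on $\alpha$. The first equation determines $L(\alpha)$.
The right side of the second is then continuous in $\alpha$ and tends to $\infty$ as
$\alpha\to0$. So for every large integer $N$ there is a solution, with
\begin{equation}\label{e4.2}
\alpha\log N\to2\log\tfrac43,\qquad\alpha^2L\to\log\tfrac43 .
\end{equation}
Fix these values, and let $\Lambda=\Lambda(\alpha)$.

A quantity is called {\em negligible} if it is $O(\eps^c)$ for some $c>0$ independent of
$N$. By \eqref{e4.2}, the numbers $\alpha^{-1}$, $L$, $N$ and $e^{\alpha L}$ are all
$\eps^{-o(1)}$. Multiplication by fixed powers of them therefore preserves negligibility.
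Note also that $\ell=\eps^{1+o(1)}$, and that $e^{-1/(3\alpha^2)}\le\eps$ because
$\log\frac43<\frac13$.

Form $M=M_N$ by attaching a cap at each vertex along $\Sigma=\{t=\sqrt\eps\}$, with
$\theta_1$ and $\theta_2$ interchanged at the negative vertices. Using fixed cutoffs in
$t/\sqrt\eps$, define $g$ to be $\eps^2g^{in}_\alpha$ for $t\le\sqrt\eps/4$, the common
Kasner metric $g_K$ for $\sqrt\eps/2\le t\le2\sqrt\eps$, and $g^{out}_{\alpha,\ell}$ for
$t\ge4\sqrt\eps$. The group $\G$ acts isometrically.

Choose a smooth invariant scale function $\varrho$ on $M$, comparable to the scale of \S 3
on the outer part and to $\eps$ times the scale of \S 2 on the caps. Thus
$c\alpha\eps\le\varrho\le C$. On the neck ${\mathcal N}=\{2\eps\le t\le\frac15\}$,
\begin{equation}\label{e4.3}
g-g_K=O(\omega),\qquad\omega(t)=t^{1/3}+(\eps/t)^{1/3},
\end{equation}
and on all of $M$,
\begin{equation}\label{e4.4}
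\varrho^{2+j}|\nabla^jE(g)|\le C\eps^{1/6},\qquad j\le4 .
\end{equation}
The constant $A$ of $g_K$ is comparable both to $\ell^2/N$ and to $\alpha\eps^2$. It
follows that $\operatorname{vol}M$ is comparable to $A$, and that
\begin{equation}\label{e4.5}
\int_M\varrho^{-2}\le CLA .
\end{equation}

The topology is as follows. The $\theta_1$-action on $Y$ has fixed set $S^2$, so
$\chi(Y)=2$ and $\chi(M)=16$. The infinite cyclic cover of $Y$ is obtained from
$\R^3\times S^1$ by surgeries on circle fibers, and so is simply connected. Attaching a cap
thus kills precisely the $\theta_0$-circle and the $\theta_1$-circle (or the
$\theta_2$-circle, at a negative vertex). Hence $\pi_1(M)=\Gamma/\Z^2=\Z/N$.

\medskip

At the scale $\varrho$, the curvature of $g$ and its first four derivatives are bounded.
Let $\|T\|_k$ be the supremum over $x\in M$ of the $C^{k,1/2}$ norm of $\exp_x^*T$ on the
ball of radius $c\varrho(x)$, with each derivative weighted by $\varrho(x)$. In these norms
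the Schauder estimates hold uniformly in $N$.

Given points $x_N\in M_N$, rescale $g$ by $\varrho(x_N)^{-2}$ and unwrap the collapsing
directions. By Propositions \ref{p2.3} and \ref{p3.1}, a subsequence converges, up to a
constant scale, to one of the following.
\begin{enumerate}
\item[(a)] If $\varrho(x_N)\ge c$: $(B\setminus\{\text{vertices}\})\times\R^2$.
\item[(b)] If $\eps\ll\varrho(x_N)\ll1$: $C_\kappa\times\R^2$, where $C_\kappa$ is the flat
cone $dt^2+\kappa^2t^2d\theta_0^2$, $t>0$.
\item[(c)] If $\varrho(x_N)\sim\eps$: $((\R^2\times\R/\Z)\setminus\{0\})\times\R$.
\item[(d)] If $\alpha\eps\ll\varrho(x_N)\ll\eps$: $(\R^3\setminus\{0\})\times\R$.
\item[(e)] If $\varrho(x_N)\sim\alpha\eps$: the Riemannian Schwarzschild manifold.
\end{enumerate}
In (b), $\kappa=\lim(t/\eps)^{p_0-1}\in[\frac34,1]$, by \eqref{e4.1}. In (a)--(d) the deck
translations become dense in the last factor, so limits of tensors on $M_N$ are constant
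along that factor.

Limits of $\G$-invariant tensors inherit the symmetries. In (a) and (b), components with an
odd number of $\R^2$ indices therefore vanish. At a vertex, and in (b)--(e), the limit is
invariant under $\theta_0\mapsto\theta_0+2\pi/3$.

On $C_\kappa$, let $j=1$ for $1$-forms and $j=2$ for trace-free symmetric $2$-tensors. An
invariant solution of $\nabla^*\nabla T=0$ is a sum of modes which are homogeneous of degrees
\begin{equation}\label{e4.6}
\pm(n/\kappa-j),\quad n\in3\Z,\qquad\text{and}\qquad|n/\kappa-j|\ge1 .
\end{equation}

\section{The Linearized Operator.}

We begin with the Schwarzschild manifold. Here $P$ has a negative eigenvalue \cite{GPY}, and
a kernel coming from translations. The symmetries exclude the latter.

\begin{lemma}\label{l5.1}
On $\R^2\times S^2$ with the metric $f^{-1}dr^2+4f\,d\phi^2+r^2g_{S^2}$, $f=1-1/r$, let
$Ph=0$ and $|h|\le Cr^{-3/4}$. Suppose $h$ is invariant under the rotation of $S^2$ by
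$2\pi/3$ about an axis, and under $\phi\mapsto-\phi$ combined with reflection in the
equator. Then $h=0$.
\end{lemma}

\begin{proof}
Schauder estimates give $|\nabla h|\le Cr^{-7/4}$, which justifies the integrations by parts
below. Both $\tr h$ and $\beta h$ are annihilated by $\nabla^*\nabla$ and decay, so they
vanish. Write
\[
h=\tfrac\sigma2(g_{\R^2}-r^2g_{S^2})+h_m+h_t ,
\]
where $g_{\R^2}=f^{-1}dr^2+4f\,d\phi^2$, $h_m$ is the mixed part, and $h_t$ consists of the
trace-free parts on the two factors. This splitting is parallel along $\R^2$. The operator
$2\mathring R$ acts on the three parts by $4r^{-3}$, $r^{-3}$ and $-2r^{-3}$.

The identity $-\Delta r^{-1}=r^{-4}$ gives the Hardy inequality
$\int f(\partial_ru)^2\ge\int r^{-3}u^2$. Let $\nabla^S$ denote covariant differentiation
in the $S^2$ directions. Then
\begin{equation}\label{e5.1}
0=\int|\nabla h|^2-2\langle\mathring Rh,h\rangle\ \ge\ \int|\nabla^Sh|^2+3r^{-3}\big(|h_t|^2-\sigma^2\big).
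\end{equation}
If $\sigma=0$, then $h_t=0$ and $\nabla^Sh=0$. So $h_m$ consists of parallel $1$-forms on
$S^2$, and $h=0$.

Decompose $h$ under $SO(2)\times SO(3)$. Each component, of frequency $k$ and degree $l$,
satisfies the same equation and bounds. We treat the components separately.

\smallskip
{\em Case $k\ne0$.} The function $u=(r-1)^{1/2}e^{-r/2}r^{-2}$ satisfies
$(-\Delta+\frac1{4f})u=(r^{-2}+4r^{-3})u$. Since $\sigma$ vanishes at $r=1$, it follows that
\[
\int f(\partial_r\sigma)^2+\frac{k^2}{4f}\sigma^2\ge\int(r^{-2}+4r^{-3})\sigma^2 .
\]
Using this for $\sigma$, in place of the Hardy inequality, gives $\sigma=0$.

\smallskip
{\em Case $k=0$, $l=1$.} No non-zero linear function on $S^2$ has the assumed symmetries, so
$\sigma=0$.

\smallskip
{\em Case $k=0$, $l\ge2$.} Put $n=l(l+1)\ge6$ and $x=1/r$. In an orthonormal frame, let
$a=h_{\phi\phi}$, $c=h_{rr}$, $v=h_{r\,\cdot}|_{S^2}$ and $h|_{S^2}=e\,g_{S^2}+T$, with $T$
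trace-free. Let $y=c-e$. Since $a+c+2e=0$, one has $\sigma=\frac23(a+y)$. Let $D^0v$ be the
trace-free symmetric part of the derivative of $v$ on the unit sphere. Dropping some
non-negative terms,
\[
r^2|\nabla^Sh|^2\ge|da|^2+|dc-2\sqrt fv|^2+2|de+\sqrt fv|^2+(\dv v+2\sqrt fy)^2
+2|D^0v-\sqrt fT|^2 .
\]
The first three terms on the right equal $\frac43|da|^2+\frac23|dy-3\sqrt fv|^2$. Also
\[
2|D^0v-\sqrt fT|^2+3x|T|^2\ge2x|D^0v|^2,\qquad
\int_{S^2}|D^0v|^2=\frac{n-2}2\int_{S^2}|v|^2 .
\]
Thus $\int_{S^2}r^2|\nabla^Sh|^2+3x|T|^2$ is at least
\[
\int_{S^2}8a^2+\tfrac23|dy-3\sqrt fv|^2+(\dv v+2\sqrt fy)^2+4x|v|^2
\ \ge\ \int_{S^2}8a^2+\Big(\frac{2n}3+4f-\frac{16fn}{n+6-2x}\Big)y^2 ,
\]
where the last step minimizes over $v$. The coefficient of $y^2$ is increasing in $n\ge6$.
At $n=6$ it equals $8-4x-48\frac{1-x}{6-x}\ge\frac83x$. Now
\[
8a^2+\tfrac83xy^2\ge2x(a+y)^2=\tfrac92x\sigma^2 ,
\]
and so \eqref{e5.1} gives $\sigma=0$.

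\smallskip
{\em Case $k=l=0$.} The part of $h$ which is odd in $\phi$ has $\sigma=0$ and so vanishes.
Let $e(r)$ be the spherical component of $h$, and put $X=\frac r2(e-e(1))\partial_r$. This is
a smooth vector field. The tensor $h-e(1)g-{\mathcal L}_Xg$ is then an infinitesimal
Ricci-flat deformation through metrics of the form $F^{-1}dr^2+4m^2F\,d\phi^2+r^2g_{S^2}$.
For such metrics, the Einstein equations say that $r(1-F)$ and $m$ are constant.
Smoothness at $r=1$ forces the variations of both constants to vanish. Hence
$h=e(1)g+{\mathcal L}_Xg$.

At infinity $h_{\phi\phi}\to e(1)$, so $e(1)=0$. Then $\tr h=0$ gives $\dv X=0$, so $r^2X(r)$
is constant. It vanishes at $r=1$, and so $h=0$.
\end{proof}

From now on, all tensors on $M$ are $\G$-invariant and $N$ is large.

\begin{lemma}\label{l5.2}
For each $\sigma\in(0,1)$ there is a constant $C$ such that every $1$-form $X$ on $M$ satisfies
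\[
\|\varrho^\sigma X\|_2\le C\|\varrho^{2+\sigma}\nabla^*\nabla X\|_0 .
\]
\end{lemma}

\begin{proof}
If not, normalize $\sup\varrho^\sigma|X|=1$ and rescale at a maximum point. The Schauder
estimates give a non-zero solution of $\nabla^*\nabla X=0$ on one of the limits (a)--(e),
with $|X|\le C\varrho^{-\sigma}$. The function $|X|$ is subharmonic.

In (c) and (d) the singularity at the origin is removable. So in (c), (d) and (e), decay at
infinity forces $X=0$. In (b), $X=0$ by \eqref{e4.6}. In (a), \eqref{e4.6} shows that $X$
tends to zero at the vertices, so that again $X=0$.
\end{proof}

The next result is the main estimate. As in \cite[Proposition 2.5]{An}, the boundary term
in Green's formula is used to show that the Cauchy data of a solution are trivial. Here the
test variations come from the families of \S 2 and \S 3.

\begin{proposition}\label{p5.3}
For each $\eta>0$ and all sufficiently large $N$, every symmetric $2$-tensor $h$ on $M$
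satisfies
\[
\|h\|_3\le\eps^{-\eta}\|\varrho^2Ph\|_1 .
\]
\end{proposition}

\begin{proof}
Suppose this fails along a sequence $N\to\infty$. Let $w=\max(1,(\eps/\varrho)^{3/4})$, so
that $w\le C\alpha^{-3/4}$, and normalize $\sup|h|/w=1$. By the Schauder estimates,
$\|\varrho^2Ph\|_1$ is negligible, and the scaled derivatives of $h$ up to order three are
bounded by $Cw$.

\smallskip
{\em Step 1: $h$ is almost an Einstein deformation.} Linearizing the last identity in
\eqref{e1.3} and using \eqref{e4.4} shows that
$\|\varrho^3(\nabla^*\nabla-\Lambda)\beta h\|_0\le\eps^c$, for some $c\in(0,1)$. Apply
Lemma \ref{l5.2} with $\sigma=1-c/2$. The term in $\Lambda$ is absorbed since
$\Lambda\to0$, and $\varrho^{-c/2}\le C(\alpha\eps)^{-c/2}$. It follows that
$\|\varrho\beta h\|_2$ is negligible. By \eqref{e1.3}, so is $\varrho^2E'(h)$.

\smallskip
{\em Step 2: the average on the neck.} Let $\bar h$ be the average of $h$ on ${\mathcal N}$
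over $(\theta_0,\theta_1,\theta_2)$. By the reflection symmetries, it has the form in Lemma
\ref{l2.1}. Below, $O_*$ denotes an error bounded by $C\omega(t)$ plus a negligible constant.

By \eqref{e4.3}, the expressions \eqref{e2.3} are $O_*$. In particular
$\partial_s^2\mu-4\mu=O_*$. Since $\mu$ is bounded, the maximum principle gives $\mu=O_*$,
and then $\partial_s\mu=O_*$. The vector $u-\frac\mu2(1,-p)$ lies in the kernel of $\mu$,
and its second derivative is $O_*$.

Integrate this equation, and the equation for $y$, starting from $\Sigma$. Note that
$\omega$ is negligible at $\Sigma$ and grows away from it at the exponential rate $\frac13$
in $s$, while $p_1-p_2=O(\alpha)$. We obtain, together with first derivatives in $s$,
\begin{equation}\label{e5.2}
\bar h=h^0+c_1k_1+c_2k_2+O_* ,
\end{equation}
where $h^0$ is diagonal, with coefficients $u^0+su^1$ and $\mu(u^0)=\mu(u^1)=0$. Put
\begin{equation}\label{e5.3}
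\dot p_i=u^1_i-p_iu^1_t,\qquad\dot q_i=u^0_i-p_i(u^0_t-u^1_t),\qquad
X=(u^0_t-u^1_t+su^1_t)\,t\partial_t .
\end{equation}
Then $h^0={\mathcal L}_Xg_K+2\sum(\dot q_i+s\dot p_i)e_i^2$. One has $p\cdot\dot p=0$, because
$\mu(u^1)=0$. Also $\one\cdot\dot p$ is negligible, by Step 1 and the formula for $\beta$ in
Lemma \ref{l2.1}, evaluated on $\Sigma$. Hence $\dot p-\dot\alpha p'$ is negligible for some
$\dot\alpha$. So at $\Sigma$, up to a negligible error in $C^1$,
\[
\bar h={\mathcal L}_Xg_K+\xi,\qquad\xi=(\dot\alpha,\dot q,c_1,c_2)\in{\mathcal V}.
\]

\smallskip
{\em Step 3: $\xi$ is negligible.} Cut $M$ along the eight copies of $\Sigma$. On the outer
part, consider the family
\[
\big(\Lambda(\alpha')/\Lambda(\alpha)\big)\,g^{out}_{\alpha',\ell'},
\]
whose Einstein constant is fixed. On a cap, consider the family $\eps'^2g^{in}_{\alpha'}$.
Interpolate each member to its own Kasner metric near $\Sigma$, using the fixed cutoffs of
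\S 4. Differentiating in $\log\ell'$ and $\alpha'$ on the outer part, and in $\log\eps'$ and
$\alpha'$ on the cap, gives four tensors $k$.

Two more are $\frac12{\mathcal L}_Zg$, with $Z=\theta_2\partial_{\theta_1}$ on the cap and
$Z=\theta_2\partial_{\theta_1}+\theta_1\partial_{\theta_2}$ on the outer part. They are well
defined, since $Z$ is defined up to Killing fields.

By Propositions \ref{p2.3} and \ref{p3.1}, each of the six tensors has
$|k|\le\eps^{-o(1)}$ and $\varrho^2E'(k)$ negligible. Near $\Sigma$, they equal the
following elements of ${\mathcal V}$:
\[
\begin{array}{ll}
\text{outer part}&\text{cap}\\[3pt]
v_1=(0,\,(0,1,1),\,0,0),&v_2=(0,\,\one-p,\,0,0),\\[2pt]
v_3=(1,\,O(1),\,0,0)+O(\alpha^{-1})v_2,\qquad&v_4=(1,\,Lp'+(0,\alpha^{-1},0)+O(1),\,0,0),\\[2pt]
v_5=(0,\,0,\,1,1),&v_6=(0,\,0,\,1,0).
\end{array}
\]
Apply \eqref{e2.4} to $h$ and $k$, using Step 1 and \eqref{e4.5}. On the outer part, the
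eight boundary components contribute equally, by symmetry. Since $v_j$ is torus-invariant,
$h$ may be replaced by $\bar h$ in $\Omega_\Sigma(h,v_j)$. By Lemma \ref{l2.2},
$A^{-1}\Omega_\Sigma(\xi,v_j)$ is therefore negligible for $j=1,\dots,6$.

We claim that the $v_j$ form a basis, with determinant bounded away from zero. It suffices
to evaluate the functionals $(\dot q_0,\ \dot q_1-\dot q_2)$, which annihilate $v_1$, on
$v_2$ and on $v_4-v_3$ modulo $v_2$. By \eqref{e2.1} and \eqref{e4.2}, up to factors
$1+O(\alpha)$ in each entry, this gives
\begin{equation}\label{e5.4}
\det\begin{pmatrix}\alpha^2&-2\alpha\\-2\alpha L&2L\end{pmatrix}=-2\alpha^2L\ \longrightarrow\ -2\log\tfrac43\ne0 .
\end{equation}
This proves the claim. The $v_j$ have size $O(\alpha^{-2})$, and \eqref{e2.5} has inverse
$O(\alpha^{-1})$. So $\xi$ is negligible.

By \eqref{e5.3}, $p\cdot\dot q=u^1_t$. Hence $u^1$ and $u^0-u^0_t(1,p)$ are negligible, and
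\eqref{e5.2} becomes
\begin{equation}\label{e5.5}
\bar h=c_N\Big(dt^2+\sum p_ie_i^2\Big)+O_*\quad\text{on }{\mathcal N},
\end{equation}
with $c_N$ bounded. Pass to a subsequence with $c_N\to c_\infty$.

\smallskip
{\em Step 4: $c_\infty=0$.} On the limit (a), $h$ subconverges to a bounded tensor
$h_\infty$ with $\nabla^*\nabla h_\infty=0$. Its three fiber components and its trace on $B$
are bounded harmonic functions, and so are constant. Its trace-free part on $B$ tends to
zero at the vertices by \eqref{e4.6}, and so vanishes. Letting $t\to0$ in the limit of
\eqref{e5.5} gives $h_\infty=c_\infty g_0$.

On the other hand,
\[
\int_M\tr Ph=-2\int_M\langle\Ric,h\rangle=-2\Lambda\int_M\tr h-2\int_M\langle E,h\rangle .
\]
Since $\Lambda\ge\alpha^2$, \eqref{e4.4} and \eqref{e4.5} show that $A^{-1}\int_M\tr h$ is
negligible. Moreover $\int_{\{\varrho\le\varrho_0\}}w\le CA(\varrho_0^2+\eps^2)$ for every
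$\varrho_0$. Hence $\int_B\tr h_\infty=0$, so that $c_\infty=0$ and $h_\infty=0$.

\smallskip
{\em Step 5: conclusion.} Choose $x_N$ with $|h|=w$ at $x_N$, and rescale there. Then
$h/w(x_N)$ subconverges to a non-zero solution of $Ph=0$ on one of the limits (a)--(e).
Case (a) is excluded by Step 4.

In (b), the limit is bounded. Its trace-free part on the cone vanishes by \eqref{e4.6}. The
other components are bounded harmonic functions, hence constant, and their averages vanish by
\eqref{e5.5}.

In (c), the singularity $O(\varrho^{-3/4})$ is removable and the limit is bounded, so it is
constant. It has rotational symmetry of order three, so it equals its average. Thus it
vanishes, by \eqref{e5.5} with $t/\eps\to\infty$.

In (d), the components are harmonic on $\R^3\setminus\{0\}$ and are $O(\varrho^{-3/4})$, so
they vanish. Case (e) is excluded by Lemma \ref{l5.1}. This contradiction proves the result.
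\end{proof}

\section{Proof of Theorem 1.1.}

We use the Bianchi-gauged Einstein operator, in the form given in \cite[\S 2]{An}:
\[
{\mathcal F}(h)=E(g+h)+\delta^*_{g+h}\beta_gh .
\]
The operator $P$ is elliptic and self-adjoint on $\G$-invariant tensors. By Proposition
\ref{p5.3} with $\eta=1/100$, it is invertible, with inverse bounded by $\eps^{-1/100}$.

By \eqref{e1.3}, ${\mathcal F}(h)=E(g)+\frac12Ph+{\mathcal Q}(h)$, where ${\mathcal Q}(0)=0$ and,
for small $h$ and $k$,
\[
\|\varrho^2({\mathcal Q}(h)-{\mathcal Q}(k))\|_1\le C\big(\eps^{1/6}+\|h\|_3+\|k\|_3\big)\|h-k\|_3 .
\]
In view of \eqref{e4.4}, the map $h\mapsto-2P^{-1}(E(g)+{\mathcal Q}(h))$ is a contraction of
the ball $\|h\|_3\le\eps^{1/8}$. Its fixed point solves ${\mathcal F}(h)=0$, and is smooth by
elliptic regularity.

Put $\hat g=g+h$ and $V=\beta_gh$. Applying $\beta_{\hat g}$ to ${\mathcal F}(h)=0$ gives
\[
(\nabla^*\nabla-\Ric)_{\hat g}V=0 .
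\]
In the scaled norms, this operator differs from $(\nabla^*\nabla)_g$ by
$O(\Lambda+\eps^{1/8})$, which tends to zero. Lemma \ref{l5.2} then gives $V=0$. Thus
\[
\Ric_{\hat g}=\Lambda\hat g,\qquad\Lambda=\pi\alpha^2(1+O(\alpha))>0 .
\]

For fixed small $\varrho_0$ and large $N$, each component of $\{\varrho\le\varrho_0\}$ has
diameter at most $C\varrho_0$. By Proposition \ref{p3.1}(i), $(M_N,\hat g)$ therefore
converges to $(B,g_0)$, and in particular has bounded diameter. In the universal cover, the
orbit of a point with $\varrho\sim1$ lies in a single torus fiber $\R^2/\Z^2$, of diameter
$O(\ell)$. So the universal cover has bounded diameter as well.

Finally, let $g_N=\frac13\Lambda\hat g$. Then $\Ric_{g_N}=3g_N$, and by \eqref{e4.2} both
$M_N$ and its universal cover have diameter at most $C\alpha\le C'/\log N$. The eigenvalue
bound follows from the inequality $\lambda_1\ge\pi^2/\diam^2$, valid on closed manifolds with
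$\Ric\ge0$ \cite{ZY}. The topological statements were proved in \S 4. \qed

\end{document}
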